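\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{hyp}{Hypothesis}[section]
\numberwithin{equation}{section}
\newcommand\R{\mathbb{R}}
\newcommand\N{\mathcal{N}}
\newcommand\db{\bar\partial}
\newcommand\e{\mathbf{e}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dv}{div}

\title{Critical points of eigenfunctions on closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the critical points of Laplace eigenfunctions on a closed Riemannian surface in the high frequency limit. If the Euler characteristic is not zero, we prove that their number tends to infinity, for every smooth metric and along every sequence of eigenfunctions. This answers a question of Yau on all closed surfaces except the torus and the Klein bottle. On these two, we show that a sequence with boundedly many critical points can exist only if the metric has the form $f(x)(dx^2+dy^2)$, as in the counterexample of Jakobson and Nadirashvili.

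In negative curvature, we obtain a lower bound by a power of the frequency. The proofs show that an eigenfunction with few critical points is a single Lagrangian state without caustics, and that the surface cannot carry such a state.
\end{abstract}

\section{Introduction}

Let $(X,g)$ be a closed connected smooth Riemannian surface, and let $u\not\equiv0$ be a real-valued solution of
\begin{equation}\label{eigen}
-h^2\Delta u=u ,
\end{equation}
where $h>0$ is the inverse of the frequency. Yau \cite[Problem 76]{Yau} asked whether the number of critical points of $u$ grows with the frequency. Jakobson and Nadirashvili \cite{JN} showed that it need not: they built a metric $f(x)(dx^2+dy^2)$ on the torus, and eigenfunctions with $h\to0$ whose number of critical points stays bounded. To our knowledge the question has remained open on every other surface, even in constant negative curvature.

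We shall write $\N(u)$ for the number of local extrema of $u$ if $u$ has finitely many critical points, and set $\N(u)=+\infty$ otherwise. Thus $u$ always has at least $\N(u)$ critical points.

\begin{theorem}\label{main}
Suppose that $\chi(X)\neq0$. Then $\N(u_n)\to+\infty$ for every sequence $(u_n)$ of solutions of \eqref{eigen} with $h_n\to0$.
\end{theorem}

No assumption is made on the curvature or on the geodesic flow, and no subsequence is discarded.

\paragraph{The torus and the Klein bottle}
On the two remaining surfaces, the symmetry present in the example of \cite{JN} cannot be avoided.

\begin{theorem}\label{torus}
Suppose that $\chi(X)=0$, and that $\N(u_n)$ is bounded along some sequence of solutions of \eqref{eigen} with $h_n\to0$. Then $(X,g)$, or its orientation cover, is isometric to the quotient of $\big(\R^2,f(x)(dx^2+dy^2)\big)$ by a lattice of translations, for some smooth $f>0$.
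\end{theorem}

In particular, the number of critical points tends to infinity for a generic metric on any closed surface.

\paragraph{A quantitative bound}
In negative curvature, we can give a rate.

\begin{theorem}\label{power}
Suppose that $(X,g)$ has negative curvature. There exist $c,h_0>0$ such that every solution of \eqref{eigen} with $h<h_0$ satisfies $\N(u)\geq h^{-c}$.
\end{theorem}

Our exponent depends on $g$ and is small, whereas the random wave model predicts about $h^{-2}$ critical points.

\paragraph{Comparison with the case of distorted plane waves}
Our starting point is Ingremeau's description \cite{Ing} of distorted plane waves in nonpositive curvature. There, a Lagrangian manifold is propagated for logarithmic times. It develops no caustics, and its sheets are graphs over the base with uniform bounds. The topology forces many sheets to pass above each point. As they have distinct directions, they cannot cancel each other, and this gives information on the wave down to the scale $h$.

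On a closed surface, the pressure condition of \cite{Ing} fails, and no such decomposition is available for a general eigenfunction. We therefore use the idea in the opposite direction. We show that an eigenfunction with few critical points consists of \emph{one} sheet and its time reverse. To prove Theorem \ref{power}, we propagate a small piece of this sheet for a logarithmic time, in the manner of \cite{Ing}, until it comes back with a second direction. For Theorems \ref{main} and \ref{torus}, the sheet is defined outside a finite set, and its existence alone constrains the topology and the metric.

\paragraph{Relation to other works}
Each nodal domain contains a local extremum, so lower bounds on the number of nodal domains give lower bounds on $\N$. Such bounds were proved by Ghosh, Reznikov and Sarnak \cite{GRS}, Jung and Zelditch \cite{JZ}, Zelditch \cite{Zel} and Jang and Jung \cite{JJ}. They require a reflection symmetry, together with arithmetic or ergodic assumptions. We do not use the equidistribution results surveyed in \cite{Non}, and we make no claim about nodal domains. In the other direction, Buhovsky, Logunov and Sodin \cite{BLS} found smooth metrics on the torus whose eigenfunctions have infinitely many isolated critical points.

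Several of our tools are classical. The function $u^2+h^2|\nabla u|^2$ is the $P$-function of Payne and Philippin \cite{PP} and Modica \cite{Mod}, and Dong \cite{Dong} applied a variant of it to nodal sets. The conjugacy between the modulus and the angle of a gradient is a standard two-dimensional device, see \cite{Ale}. We also use the Courant--Lebesgue argument for monotone functions, the stress tensor, and Kostant's transport of Killing fields \cite{Kos}. What we believe to be new is the control of the $P$-function by the number of extrema, the almost holomorphic quadratic differential of Proposition \ref{holo}, and the treatment of the sphere.

\paragraph{Organisation of the paper}
Section 2 fixes the assumptions and notation. In Section 3 we state the results on the structure of eigenfunctions with few critical points, which are proved in Sections 4 and 5. Theorems \ref{main} and \ref{torus} are proved in Section 6, and Theorem \ref{power} in Section 7. Appendix A lists the facts from semiclassical analysis needed in Section 7.

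\section{General assumptions}

\subsection{Assumptions on the surface}
Passing to the orientation cover doubles both $\chi(X)$ and $\N(u)$, so we shall assume that $X$ is oriented. We write $K$ for the Gaussian curvature and $J$ for the rotation by $\pi/2$. In an isothermal coordinate $z=x+iy$, we write $g=\sigma|dz|^2$, $\partial=\frac12(\partial_x-i\partial_y)$ and $\db=\frac12(\partial_x+i\partial_y)$. In Sections 3 to 5, the constants $C,c>0$ depend only on $(X,g)$ and on the chart in use, unless we say otherwise.

\subsection{Assumptions on the eigenfunctions}
By the definition of $\N$, we may restrict ourselves to the following case.

\begin{hyp}\label{finite}
The function $u$ solves \eqref{eigen} and has finitely many critical points.
\end{hyp}

We write $\ind(p)$ for the index of $\nabla u$ at a critical point $p$, and $\Sigma(u)$ for the set of critical points of non-zero index.

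\begin{lemma}\label{index}
We have $\ind(p)\leq1$, with equality exactly at local extrema. If $u(p)=0$, then $\ind(p)<0$. Moreover, $\#\Sigma(u)\leq C\N(u)$.
\end{lemma}

\begin{proof}
If $u(p)\neq0$, then $\Delta u(p)\neq0$, so the Hessian is not zero. By the Morse lemma with parameters, $u=u(p)\pm x^2+f(y)$ in suitable coordinates. The index belongs to $\{-1,0,1\}$, and equals $1$ exactly when $f$ has an extremum of the same type as $\pm x^2$. If $u(p)=0$, the leading Taylor term of $u$ is a harmonic polynomial of degree $k\geq2$ (see \cite{Bers}), and the index is $1-k$. The last claim follows from $\sum_p\ind(p)=\chi(X)$ and $\N(u)\geq2$.
\end{proof}

\subsection{Amplitude and direction}
Set
\[
V=h\nabla u,\qquad P=u^2+|V|^2,\qquad D=u^2-|V|^2=-h\dv(uV).
\]
For a plane wave, $P$ is the square of the amplitude. Every critical point of $u$ is a critical point of $P$, and by Lemma \ref{index} we have $P>0$ outside $\Sigma(u)$. Away from the critical points, we define
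\[
\e=V/|V|,\qquad \omega(Z)=\langle\nabla_Z\e,J\e\rangle,\qquad \psi=\arccos(u/\sqrt P)\in(0,\pi).
\]
The one-form $\omega$ satisfies $d\omega=-K\,dA$. In an isothermal coordinate, let $\varphi\in\R/2\pi\mathbb{Z}$ be the angle from $\partial_x$ to $V$. Then $d\varphi-\omega$ is a smooth one-form which does not depend on $u$. Finally, we put
\[
w=2h\,\partial u=\sqrt\sigma\,|V|e^{-i\varphi},\qquad \Psi=w^2-2hu\,\partial w .
\]

\section{Main results}

Throughout this section, Hypothesis \ref{finite} holds and $\N=\N(u)$.

\subsection{Results on the amplitude}
The first result says that, whatever the frequency, the amplitude can only vary at the cost of creating extrema.

\begin{proposition}\label{ampl}
(i) For every regular value $t>0$ of $P$ and every bounded interval $I$,
\begin{equation}\label{energy}
\int_{\{P=t\}}\frac{|\nabla P|}{|V|^2}\,ds\leq C\N,
\qquad
\int_{\{\log P\in I\}}\frac{|\nabla P|^2}{P|V|^2}\,dA\leq C\N|I|.
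\end{equation}

(ii) Let $0<r<R\leq c$, and suppose that the closed ball $B(p,R)$ does not meet $\Sigma(u)$. Let $\ell$ be the function $\log P$ truncated to some interval. Then
\begin{equation}\label{osc}
\osc_{B(p,r)}\ell\leq CR^2+C\Big(\frac{1}{\log(R/r)}\int_{B(p,R)}|\nabla\ell|^2\Big)^{1/2}.
\end{equation}
\end{proposition}

Since $|V|^2\leq P$, the second bound in \eqref{energy} gives
\begin{equation}\label{dirichlet}
\int_X|\nabla\ell|^2\leq C\N|I|\qquad\text{if $\ell$ is $\log P$ truncated to $I$.}
\end{equation}

\subsection{Results on the direction}
We denote by $\mathbb{D}_r$ concentric discs of radius $r$ in an isothermal chart. We fix a radial mollifier $\eta$ supported in the unit disc, and write $\eta_s=s^{-2}\eta(\cdot/s)$.

\begin{proposition}\label{holo}
Suppose that $h^{1/2}\leq r\leq1$ and that $\frac13\leq P\leq3$ on $\mathbb{D}_{5r}$. There is a holomorphic function $Q$ on $\mathbb{D}_{2r}$, with $|Q|\leq C$, such that
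\begin{gather}
|\eta_s*(P\Psi)-Q|\leq C\N\,h/s\quad\text{on }\mathbb{D}_{2r},\quad\text{for }h\leq s\leq r,\label{holoA}\\
\|P\Psi-Q\|_{L^2(\mathbb{D}_r)}+\|\sigma P^2e^{-2i\varphi}-Q\|_{L^2(\mathbb{D}_r)}\leq C\N h^{1/2}.\label{holoB}
\end{gather}
\end{proposition}

\subsection{Eigenfunctions with a bounded number of extrema}

\begin{theorem}\label{sheet}
Let $(u_n)$ be solutions of \eqref{eigen} with $h_n\to0$ and $\N(u_n)\leq N<\infty$. After extracting a subsequence and multiplying each $u_n$ by a constant, there are a finite set $\Sigma$, a smooth function $E>0$ on $X\setminus\Sigma$, and a holomorphic quadratic differential $\mathcal{Q}$ without zeros on $X\setminus\Sigma$, with the following properties.

(i) Each compact subset of $X\setminus\Sigma$ is disjoint from $\Sigma(u_n)$ for large $n$, and $P_n\to E$ uniformly on it.

(ii) In any local coordinate $z=x+iy$ in which $\mathcal{Q}=dz^2$, the function $E$ depends only on $x$, we have $g=E(x)^{-2}|dz|^2$, and $\sin\varphi_n\to0$ in $L^2_{loc}$.

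(iii) In such a coordinate, if $z_n\to z_0$, then the functions $\zeta\mapsto u_n(z_n+h_n\zeta)$ form a relatively compact sequence in $C^\infty_{loc}(\mathbb{C})$. All its limits have the form $\sqrt{E(z_0)}\cos\big(\Re\zeta/E(z_0)+\theta_0\big)$.
\end{theorem}

In the language of \cite{Ing}, $u_n$ is the real part of a single Lagrangian state, whose Lagrangian manifold projects smoothly on $X\setminus\Sigma$. Its rays are the lines $y=\mathrm{const}$, and its amplitude is the inverse square root of their Jacobian.

\section{Proofs of the results concerning the amplitude}

\subsection{A flux formula}

\begin{lemma}\label{conj}
Away from the critical points of $u$, we have $2|V|^2\omega(Z)=dP(JZ)$ for every vector $Z$. In particular,
\begin{equation}\label{wedge}
|\omega\wedge dP|=\frac{|\nabla P|^2}{2|V|^2}\,dA .
\end{equation}
\end{lemma}

\begin{proof}
Let $H$ be the Hessian of $u$, so that $\omega(Z)=H(Z,J\e)/|\nabla u|$. By \eqref{eigen}, we have $u+h^2H(\e,\e)=-h^2H(J\e,J\e)$. Hence
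\begin{align*}
dP(J\e)&=2h^2|\nabla u|\,H(\e,J\e)=2|V|^2\omega(\e),\\
dP(\e)&=2|\nabla u|\big(u+h^2H(\e,\e)\big)=-2|V|^2\omega(J\e).\qedhere
\end{align*}
\end{proof}

Let $t>0$ be a regular value of $P$, and let $\Omega$ be a union of components of $\{P>t\}$. There is no critical point of $u$ on $\partial\Omega$. If $Z$ is the positive unit tangent of $\partial\Omega$, then $JZ$ is the inward normal, so $dP(JZ)=|\nabla P|$. We apply the Stokes formula to $\omega$ on $\Omega$ with small discs around the critical points removed, and get
\begin{equation}\label{flux}
\int_{\partial\Omega}\frac{|\nabla P|}{2|V|^2}\,ds=\oint_{\partial\Omega}\omega=2\pi\sum_{p\in\Omega}\ind(p)-\int_\Omega K\,dA .
\end{equation}
For a union of components of $\{P<t\}$, the same holds with the sign of the first integral reversed.

\subsection{Proof of Proposition \ref{ampl}}
\begin{proof}
Take $\Omega=\{P>t\}$ in \eqref{flux}. By Lemma \ref{index}, the sum of the indices is at most $\N$. This is the first bound in \eqref{energy}. The second follows from Sard's theorem and the coarea formula for $\log P$.

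For (ii), we first prove an approximate maximum principle. Let $B=B(p,r')$ with $r'\leq R$. For $\tau$ between $\max_{\partial B}\log P$ and $\max_B\log P$, let $\Omega_\tau=B\cap\{\log P>\tau\}$, and let $a(\tau)$ be its area. All the critical points in $B$ have index zero. So for regular $\tau$, formula \eqref{flux} and the bound $|V|^2\leq P$ give
\[
\int_{\partial\Omega_\tau}|\nabla\log P|\,ds\leq Ca(\tau).
\]
By the isoperimetric and Cauchy--Schwarz inequalities, for almost every $\tau$,
\[
c\,a(\tau)\leq|\partial\Omega_\tau|^2
\leq\int_{\partial\Omega_\tau}|\nabla\log P|\int_{\partial\Omega_\tau}\frac1{|\nabla\log P|}
\leq -C\,a(\tau)\,a'(\tau).
\]
Hence $-a'\geq c$, and $\max_B\log P\leq\max_{\partial B}\log P+CR^2$. The same argument with sublevel sets gives $\min_B\log P\geq\min_{\partial B}\log P-CR^2$.

Both inequalities are preserved by truncation. Therefore, for $r\leq r'\leq R$,
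\[
\Big(\osc_{B(p,r)}\ell-CR^2\Big)_+^2\leq\Big(\osc_{\partial B(p,r')}\ell\Big)^2\leq Cr'\int_{\partial B(p,r')}|\nabla\ell|^2ds .
\]
Integrating against $dr'/r'$ gives \eqref{osc}.
\end{proof}

\section{Proofs of the results concerning the direction}

\subsection{Algebraic identities}

\begin{lemma}\label{alg}
Let $\beta=w\,du-u\,dw$. In an isothermal coordinate, we have
\begin{align}
\bar w\,\Psi&=\sigma Pw-2hu\big(\sigma\,\partial P+|V|^2\partial\sigma\big),\label{A1}\\
\db\Psi&=-\sigma\,\partial P+D\,\partial\sigma,\label{A2}\\
\db(P\Psi)\,dz\wedge d\bar z&=2h\,\beta\wedge dP+PD\,\partial\sigma\,dz\wedge d\bar z .\label{A3}
\end{align}
\end{lemma}

\begin{proof}
Equation \eqref{eigen} reads $\db w=\partial\bar w=-\sigma u/(2h)$. Differentiating $\sigma P=\sigma u^2+w\bar w$ gives
\[
\bar w\,\partial w=\sigma\,\partial P+|V|^2\partial\sigma-\frac{\sigma uw}{2h}.
\]
Substituting this in $\bar w\Psi=\sigma|V|^2w-2hu\,\bar w\,\partial w$ gives \eqref{A1}. Substituting it in
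\[
\db\Psi=2w\,\db w-\bar w\,\partial w+u\,\partial(\sigma u)=-\frac{\sigma uw}{2h}-\bar w\,\partial w+u^2\partial\sigma
\]
gives \eqref{A2}. Finally, $2h\beta=\Psi\,dz+\sigma P\,d\bar z$. Hence $2h\,\beta\wedge dP=(\Psi\,\db P-\sigma P\,\partial P)\,dz\wedge d\bar z$, and \eqref{A3} follows from \eqref{A2}.
\end{proof}

\subsection{Proof of Proposition \ref{holo}}
\begin{proof}
Interior elliptic estimates at scale $h$ give $|\Psi|\leq C$ on $\mathbb{D}_{4r}$. By \eqref{energy} and \eqref{wedge},
\begin{equation}\label{loc}
\int_{\mathbb{D}_{5r}}|\omega\wedge dP|+\int_{\mathbb{D}_{5r}}\frac{|\nabla P|^2}{|V|^2}+\int_{\mathbb{D}_{5r}}|\nabla P|^2\leq C\N .
\end{equation}

\emph{Step 1: $P\Psi$ is almost holomorphic.} We claim that, for every $\phi\in C_c^\infty(\mathbb{D}_{4r})$,
\begin{equation}\label{weak}
\Big|\int P\Psi\,\db\phi\Big|\leq C\N h\big(\|\phi\|_{L^\infty}+\|\nabla\phi\|_{L^2}\big).
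\end{equation}
We estimate the two terms of \eqref{A3}. For the second one, we write $D=-h\dv(uV)$, integrate by parts and use \eqref{loc}. For the first one, we use $u=\sqrt P\cos\psi$ and $|V|=\sqrt P\sin\psi$, which give
\[
\beta=\sqrt\sigma\,e^{-i\varphi}\Big(-P\,d\psi+u|V|\big(i\,d\varphi-d\log\sqrt\sigma\big)\Big).
\]
Put $f=\phi\sqrt\sigma e^{-i\varphi}$. The form $\psi fP\,dP$ is bounded, so the finitely many critical points give no boundary terms in the Stokes formula. Thus
\[
\int\phi\,\beta\wedge dP=\int\psi P\,df\wedge dP+\int f\,u|V|\big(i\,d\varphi-d\log\sqrt\sigma\big)\wedge dP .
\]
Since $d\varphi-\omega$ is bounded, the right-hand side is at most
\[
C\int|\phi|\,|\omega\wedge dP|+C\int\big(|\phi|+|\nabla\phi|\big)|\nabla P| .
\]
Together with \eqref{loc}, this proves \eqref{weak}.

\emph{Step 2: the function $Q$.} Take $\chi\in C_c^\infty(\mathbb{D}_{4r})$ equal to $1$ on $\mathbb{D}_{3r}$, with $|\nabla\chi|\leq C/r$, and set
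\[
Q(z_0)=-\frac1\pi\int\frac{P\Psi\,\db\chi}{z-z_0}\,dx\,dy .
\]
This function is holomorphic and bounded by $C$ on $\mathbb{D}_{2r}$. For $z_0\in\mathbb{D}_{2r}$ and $h\leq s\leq r$, we apply \eqref{weak} to
\[
\phi(z)=\chi(z)\Big(\eta_s*\frac1{\pi z}\Big)(z-z_0).
\]
We have $\|\phi\|_{L^\infty}+\|\nabla\phi\|_{L^2}\leq C/s$. As $\eta$ is radial, $\eta_s*z^{-1}=z^{-1}$ for $|z|\geq s$. Hence $\int P\Psi\,\db\phi=\eta_s*(P\Psi)(z_0)-Q(z_0)$, and \eqref{holoA} follows.

\emph{Step 3: removing the mollifier.} By \eqref{A2} and \eqref{loc},
\[
\|\nabla(\chi\Psi)\|_{L^2}\leq C\|\db(\chi\Psi)\|_{L^2}\leq C\sqrt\N .
\]
So $\|\nabla(P\Psi)\|_{L^2(\mathbb{D}_{2r})}\leq C\sqrt\N$, and $\|P\Psi-\eta_s*(P\Psi)\|_{L^2(\mathbb{D}_r)}\leq Cs\sqrt\N$. Taking $s=h^{1/2}$ in this bound and in \eqref{holoA} controls the first term of \eqref{holoB}. Dividing \eqref{A1} by $\bar w$, we get
\[
|\Psi-\sigma Pe^{-2i\varphi}|\leq Ch\Big(1+\frac{|\nabla P|}{|V|}\Big).
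\]
By \eqref{loc}, the right-hand side has $L^2$ norm at most $Ch\sqrt\N$. This controls the second term.
\end{proof}

\subsection{Proof of Theorem \ref{sheet}}
\begin{proof}
(i) By Lemma \ref{index}, the sets $\Sigma(u_n)$ have bounded cardinality. After extraction they converge to a finite set $\Sigma$. Suppose that $B(p,R)$ avoids $\Sigma(u_n)$. We apply \eqref{osc} and \eqref{dirichlet} with $I$ equal to the range of $\log P_n$ on $B(p,r)$. This gives $|I|\leq CR^2+C\big(N|I|/\log(R/r)\big)^{1/2}$, that is,
\[
\osc_{B(p,r)}\log P_n\leq CR^2+\frac{CN}{\log(R/r)}.
\]
Taking $R=\sqrt r$, we see that $(\log P_n)$ is equicontinuous on compact subsets of the connected set $X\setminus\Sigma$. We normalise $u_n$ so that $P_n=1$ at a fixed point of this set. By the Arzel\`a--Ascoli theorem, after extraction $P_n$ converges locally uniformly to a continuous function $E>0$.

(ii) The expression
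\[
\sigma P_n^2e^{-2i\varphi_n}dz^2=P_n^2|V_n|^{-2}w_n^2\,dz^2
\]
does not depend on the isothermal coordinate. It is a locally bounded measurable quadratic differential on $X\setminus\Sigma$. After extraction, it converges weakly in $L^2_{loc}$ to some $\mathcal{Q}=Q\,dz^2$.

Near any point of $X\setminus\Sigma$, Proposition \ref{holo} applies on a fixed small disc to a fixed multiple of $u_n$. It provides bounded holomorphic functions $Q_n$. By \eqref{holoB}, they converge weakly to $Q$, hence locally uniformly. Therefore $Q$ is holomorphic, and
\[
\sigma P_n^2e^{-2i\varphi_n}\to Q,\qquad \Psi_n\to Q/E\qquad\text{in }L^2_{loc}.
\]
In particular $|Q|=\sigma E^2$, so $E$ is smooth and $Q$ has no zeros.

Since $D_n=-h_n\dv(u_nV_n)\to0$ in distributions, \eqref{A2} gives $\db(Q/E)=-\sigma\,\partial E$ in every isothermal coordinate. Choose one in which $Q=1$. Then $\sigma=E^{-2}$, and the equation becomes $\db E=\partial E$, that is, $\partial_yE=0$. Moreover $e^{-2i\varphi_n}\to1$ in $L^2_{loc}$.

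(iii) Relative compactness follows from elliptic estimates. Let $v$ be a limit, and let $E_0=E(z_0)$. Then $v$ solves $-E_0^2\Delta v=v$ in the Euclidean plane, and $v^2+E_0^2|\nabla v|^2\equiv E_0$. By the computation of Lemma \ref{conj}, the direction of $\nabla v$ is locally constant where $\nabla v\neq0$. So some directional derivative of $v$ vanishes on an open set, hence everywhere by analyticity. Thus $v$ is a plane wave of amplitude $\sqrt{E_0}$, in some direction $\varphi_0$.

Along the corresponding subsequence, $(P_n\Psi_n)(z_n+h_n\zeta)$ converges locally uniformly to the constant $e^{-2i\varphi_0}$. We use \eqref{holoA} with $s=Mh_n$, and recall that $Q_n\to1$ locally uniformly. This gives $|e^{-2i\varphi_0}-1|\leq C'/M$ for every $M\geq1$, with $C'$ independent of $M$. Hence $\varphi_0\in\pi\mathbb{Z}$.
\end{proof}

\section{Surfaces carrying a single sheet}

In this section, $(u_n)$ is a sequence as in Theorem \ref{sheet}. Constants may now depend on $N$ and $E$, but not on $n$.

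\subsection{A Killing field}
By Theorem \ref{sheet} (ii), $Y=\partial_y$ is a Killing field in each coordinate where $\mathcal{Q}=dz^2$. It is defined up to sign on $X\setminus\Sigma$, and $|Y|=1/E$.

\begin{lemma}\label{killing}
Near each point of $\Sigma$, $Y$ has a single-valued determination which extends to a smooth Killing field. Each zero of the extension has index $+1$.
\end{lemma}

\begin{proof}
Write $\nabla Y=aJ$. The second covariant derivative of a Killing field is given by the curvature tensor applied to the field. Hence $(Y,a)$ is parallel for a linear connection on $TX\oplus\R$ which is smooth on the whole of $X$ (see \cite{Kos}).

The holonomy along a circle of radius $\varepsilon$ around $p\in\Sigma$ is $\mathrm{Id}+O(\varepsilon)$. It cannot send a non-zero vector to its opposite, so $Y$ is single-valued on a punctured disc. Parallel transport along radii shows that $Y$ is bounded. In an isothermal coordinate $Y$ is holomorphic, so it extends smoothly to $p$, and the extension is a Killing field. If $Y(p)=0$, then $a(p)\neq0$, because a non-trivial parallel section does not vanish. The index is then $+1$.
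\end{proof}

By the Poincar\'e--Hopf theorem for the line field $\R Y$, the Euler characteristic $\chi(X)$ equals the number of zeros of $Y$. So $\chi(X)\geq0$, which proves Theorem \ref{main} when $\chi(X)<0$.

\subsection{Proof of Theorem \ref{torus}}
\begin{proof}
If $\chi(X)=0$, then $Y$ has no zeros. Since $\mathcal{Q}(Y,Y)=-1$, the differential $\mathcal{Q}$ extends holomorphically to $X$. Write $X=\mathbb{C}/\Lambda$ as a Riemann surface. Then $\mathcal{Q}$ is a non-zero constant multiple of $dz^2$, and after a linear change of coordinate we have $\mathcal{Q}=dz^2$. In this coordinate $g=\sigma|dz|^2$ with $\partial_y\sigma=0$.
\end{proof}

\subsection{The case of the sphere}
It remains to exclude $\chi(X)=2$. The limit described by Theorem \ref{sheet} is then not absurd in itself: it is that of zonal eigenfunctions on a surface of revolution. The wave fronts of $u_n$ are either closed curves or spirals. We shall see that closed curves create extrema, and that spirals are forbidden by the conservation of angular momentum.

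As $X$ is simply connected, $Y$ is a globally defined Killing field. Near one of its zeros, it generates rotations, and $|Y|$ increases strictly with the distance to the zero. We may thus choose a closed annulus
\[
A=[x_1,x_2]\times\R/L\mathbb{Z}\subset X\setminus\Sigma,
\]
on which $\mathcal{Q}=dz^2$, $Y=\partial_y$, $\sigma=E(x)^{-2}$, and $E$ is strictly monotone. From now on we omit the index $n$.

Put $q=|V|\cos\varphi=Eh\,\partial_xu$. By Theorem \ref{sheet} (iii), for large $n$ the function $u-iq$ does not vanish on $A$, and its argument $\theta:A\to\R/2\pi\mathbb{Z}$ satisfies
\begin{equation}\label{unif}
h\,\partial_x\theta\to1/E,\qquad h\,\partial_y\theta\to0,\qquad |V|\sin\varphi\to0\qquad\text{uniformly on }A .
\end{equation}
Let $m$ be the degree of $\theta$ around the annulus.

\begin{lemma}\label{winding}
For $n$ large enough, $m=0$.
\end{lemma}

\begin{proof}
\emph{Step 1: choice of a curve.} Fix a compact interval $I$ of positive length in the interior of $E(A)$. By \eqref{energy}, $\nabla P$ is bounded in $L^2(A)$, and by Theorem \ref{sheet} (ii), $\sin\varphi\to0$ in $L^2(A)$. By the coarea formula, we can choose regular values $t=t_n\in I$ such that $\{P=t\}\cap A$ has bounded length, and such that the integral of $|\sin\varphi|$ along it tends to $0$.

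This set separates the two boundary circles of $A$. So one of its components $\Gamma$ is a simple closed curve going once around $A$. By Lemma \ref{conj} and \eqref{energy}, we have $\oint_\Gamma|\omega|\leq C$. Therefore
\begin{equation}\label{curve}
|\Gamma|+\oint_\Gamma|d\varphi|\leq C,\qquad\oint_\Gamma|\sin\varphi|\,ds\to0 .
\end{equation}

\emph{Step 2: angular momentum.} By \eqref{eigen}, the symmetric tensor
\[
T=V\otimes V+\tfrac12D\,g=\tfrac12P\,g-JV\otimes JV
\]
is divergence free. As $Y$ is a Killing field, both $Y$ and $TY$ are divergence free on $X$. The curve $\Gamma$ bounds a disc in the sphere, so their fluxes through $\Gamma$ vanish. Since $P$ is constant on $\Gamma$, the flux of $\langle JV,Y\rangle JV$ vanishes too.

Now $\langle JV,Y\rangle=\sqrt\sigma|V|\cos\varphi$, and the flux element of $JV$ is $\pm h\,du$. On $\Gamma$ we have $|V|\,du=dG$, where $G=G(u)=\int_0^u\sqrt{t-v^2}\,dv$. Hence $\oint_\Gamma\sqrt\sigma\cos\varphi\,dG=0$, and an integration by parts gives
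\begin{equation}\label{torque}
\oint_\Gamma G\sqrt\sigma\,\sin\varphi\,d\varphi=\oint_\Gamma G\,(\sqrt\sigma)'\cos\varphi\,dx .
\end{equation}

Along $\Gamma$, we have $\sqrt\sigma(\cos\varphi\,dx+\sin\varphi\,dy)=h\,du/|V|=-h\,d\psi$. So the right-hand side of \eqref{torque} equals
\[
-\oint_\Gamma G\,(\sqrt\sigma)'\sin\varphi\,dy-h\oint_\Gamma G\,(\log\sqrt\sigma)'\,d\psi .
\]
The first term tends to $0$ by \eqref{curve}. On $\Gamma$, $G$ is a function of $\psi\in(0,\pi)$ with a bounded primitive. Integrating by parts, we see that the second term is $O(h)$. Finally, $\sqrt\sigma=1/E=1/t+o(1)$ uniformly on $\Gamma$. Writing $S=G(u)/G(\sqrt t)\in[-1,1]$, we obtain from \eqref{curve} and \eqref{torque} that
\begin{equation}\label{area}
\oint_\Gamma S\,d(\cos\varphi)\to0 .
\end{equation}

\emph{Step 3: the degree.} Fix $\delta\in(0,\frac12)$, and let $\kappa(v)$ be the number $v/(1-\delta)$ truncated to $[-1,1]$. Where $|S|<1-\delta$, the function $|V|$ is bounded below, so $\sin\varphi\to0$ uniformly there by \eqref{unif}. Hence, for large $n$, the loop $\big(\kappa(S),\kappa(\cos\varphi)\big)$ lies on the boundary of the square $[-1,1]^2$. Its two coordinates have the same signs as $u$ and $q$, so it has degree $\pm m$. Therefore
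\[
\oint_\Gamma\kappa(S)\,d\kappa(\cos\varphi)=\pm4m .
\]
We have $|\kappa(S)-S|\leq\delta$, and $\varphi\mapsto\kappa(\cos\varphi)-\cos\varphi$ is $C\sqrt\delta$-Lipschitz. By \eqref{curve} and \eqref{area}, we get $4|m|\leq C\sqrt\delta+o(1)$. As $m$ is an integer, the lemma follows by taking $\delta$ small.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
By Lemma \ref{winding}, $\theta$ lifts to a real-valued function on $A$. By \eqref{unif}, it oscillates by $o(1/h)$ on each boundary circle, and increases by at least $c/h$ from one to the other. So for large $n$ there is an integer $k$ such that
\[
\{\tfrac\pi2+k\pi\leq\theta\leq\tfrac\pi2+(k+1)\pi\}
\]
is a compact subset of the interior of $A$, with non-empty interior. The function $u$ vanishes on the boundary of this set and is not identically zero on it. Hence $u$ has a local extremum in $A$. This point belongs to $\Sigma(u_n)$, which contradicts Theorem \ref{sheet} (i).
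\end{proof}

\section{Propagation of the sheet in negative curvature}

We now assume that $-b^2\leq K\leq-a^2<0$, so that $\chi(X)<0$. We identify $S^*X$ with the unit tangent bundle, and write $\Phi^t$ for the geodesic flow and $\tilde X$ for the universal cover.

\subsection{Existence of two sheets}
The following lemma plays the role of \cite[Corollary 4.2]{Ing}.

\begin{lemma}\label{two}
For each $L_0>0$ there exist $R_0,\vartheta>0$ with the following property. Let $\xi$ be a unit vector field with $|\nabla\xi|\leq L_0$ on a ball $\tilde B\subset\tilde X$ of radius $R_0$. Then there is a ball $B'\subset X$ of radius $\vartheta$ such that every point of $B'$ has two preimages in $\tilde B$ at which the projections $\xi',\xi''$ of $\xi$ satisfy $|\langle\xi',J\xi''\rangle|\geq\vartheta$.
\end{lemma}

\begin{proof}
Suppose that, for every integer $k$, there is such a field on a ball of radius $k$ with $|\langle\xi',J\xi''\rangle|\leq1/k$ for all pairs of points having the same image in $X$. We move the centres into a compact set by deck transformations and apply the Arzel\`a--Ascoli theorem. The limit is a continuous unit field on $\tilde X$ which spans a line field invariant under $\pi_1(X)$. This is impossible, since $\chi(X)\neq0$.

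So there is a $k$ such that, on any ball of radius $k$, some pair satisfies $|\langle\xi',J\xi''\rangle|>1/k$. Take $R_0=k+1$. By the bound on $\nabla\xi$, the weaker inequality with $1/(2k)$ holds above a ball of fixed radius.
\end{proof}

\subsection{Proof of Theorem \ref{power}}
\begin{proof}
We normalise $\|u\|_{L^2}=1$, so that $\int_XP=2$, and we use a fixed finite isothermal atlas. Let $r=h^\alpha$, where $\alpha\in(0,\frac13)$ will be chosen at the end. We assume that $\N(u)\leq r^{-1/2}$, and we seek a contradiction for small $h$. A quantity will be called \emph{negligible} if it is $O(h^{1/2}r^{-C})$. In this proof, the exponents of $r$ never depend on $\alpha$.

\emph{Step 1: good points.} Let $\ell$ be $\log P$ truncated to $[-3|\log h|,3|\log h|]$. Let $C_0$ be a large constant and $\varepsilon_0$ a small one. We call $p$ \emph{good} if the closed ball $B(p,2C_0r)$ avoids $\Sigma(u)$ and $\int_{B(p,2C_0r)}|\nabla\ell|^2\leq\varepsilon_0$.

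Consider a maximal disjoint family of balls $B(p,2C_0r)$ centred at points which are not good. By Lemma \ref{index} and \eqref{dirichlet}, it has $O(r^{-1/2}|\log h|)$ elements, and the doubled balls cover all such points. So these points form a set whose area tends to $0$. By \eqref{ball}, the integral of $u^2$ over this set is $O(r^{1/2}|\log h|)$. In particular, there is a good point $p_0$ with $P(p_0)\geq c$.

We claim that for every good point $p$ there is a unit vector field $\nu$ on $B(p,r)$ such that
\begin{equation}\label{align}
|\nabla^k\nu|\leq C_kr^{-k},\qquad \|\langle V,J\nu\rangle\|_{L^2(B(p,r))}\ \text{ is negligible.}
\end{equation}
By \eqref{osc}, $\ell$ oscillates by at most $1$ on $B(p,C_0r)$. Elliptic estimates give $P\leq Ch^{-2}$, so the upper truncation plays no role. Hence either $P\leq3h^3$ on this ball, and \eqref{align} is trivial, or
\[
\tfrac13P(p)\leq P\leq3P(p)\quad\text{on }B(p,C_0r).
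\]
In the second case $P(p)\leq Cr^{-2}$. We apply Proposition \ref{holo} to $u/\sqrt{P(p)}$, with a radius $r'$ comparable to $r$ such that $B(p,r)\subset\mathbb{D}_{r'/2}$ and $\mathbb{D}_{5r'}\subset B(p,C_0r)$.

By the Cauchy estimates, $|\partial^kQ|\leq C_kr^{-k}$ on $\mathbb{D}_{r'}$. Since $\N h^{1/2}=o(r)$, the bound \eqref{holoB} then forces $|Q|\geq c$ on $\mathbb{D}_{r'/2}$. Let $\nu$ be a unit field whose angle $\varphi_\nu$ satisfies $e^{-2i\varphi_\nu}=Q/|Q|$. We have $|\sin(\varphi-\varphi_\nu)|\leq C|\sigma P^2e^{-2i\varphi}-Q|$ for the rescaled function, so \eqref{align} follows from \eqref{holoB}.

\emph{Step 2: propagation without caustics.} Let $\nu_0$ be the field attached to $p_0$, and let $\gamma(y)$, $|y|<\varepsilon r^2$, be the integral curve of $J\nu_0$ through $p_0$. Write $\nabla_{\gamma'}\nu_0=U_0(y)\gamma'$. Keeping $\gamma$ and replacing $\nu_0$ by $-\nu_0$ if necessary, we may assume that $U_0(0)\geq0$. Since $|U_0'|\leq Cr^{-2}$, we have $U_0\geq-a/2$ if the constant $\varepsilon$ is small enough.

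Lift $\gamma$ to $\tilde X$, and set $F(t,y)=\exp_{\gamma(y)}\big(t\nu_0(\gamma(y))\big)$. The pull-back of the metric by $F$ is $dt^2+j(t,y)^2dy^2$, where $\partial_t^2j+Kj=0$, $j(0,y)=1$ and $\partial_tj(0,y)=U_0(y)$. The function $U=\partial_tj/j$ solves $\partial_tU+U^2+K=0$. By comparison,
\[
a\tanh(at-t_0)\leq U(t,y)\leq b\coth(bt)\quad\text{for }t>0,\qquad\text{where }\tanh t_0=\tfrac12 .
\]
Hence $j\geq ce^{at}$, so $F$ is a local isometry, and $|\nabla\partial_t|=|U|\leq L_0:=b\coth b$ for $t\geq1$.

Let $R_0,\vartheta$ be given by Lemma \ref{two}, and put $t_*=\frac3a|\log r|$. For $|t-t_*|\leq R_0$ we have $j\geq cr^{-3}$. So for small $h$, the geodesics of length $R_0$ issued from $(t_*,0)$ stay in a compact subset of $(1,\infty)\times(-\varepsilon r^2,\varepsilon r^2)$. The exponential map of $\tilde X$ is a diffeomorphism, so lifting radial geodesics gives a smooth right inverse of $F$ on $\tilde B=B(F(t_*,0),R_0)$. It turns $\partial_t$ into a unit field on $\tilde B$ to which Lemma \ref{two} applies.

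By Step 1, the ball $B'$ contains a good point $p_1$. Let $\nu_1$ be the field attached to it. At least one of the two directions above $p_1$ makes an angle with $\nu_1(p_1)$ whose sine is at least $\vartheta/2$ in absolute value. We have thus found $y$, and $t\in[0,t_*+R_0]$, such that $\rho_0=\nu_0(\gamma(y))$ and $\rho_1=\Phi^t(\rho_0)$ satisfy
\begin{equation}\label{cross}
\rho_1\in S^*_{p_1}X,\qquad |\langle\rho_1,J\nu_1(p_1)\rangle|\geq\vartheta/2 .
\end{equation}

\emph{Step 3: the sheets do not cancel.} The map $\Phi^t$ is $r^{-C}$-Lipschitz. So we can fix $C_1\geq3$ such that, with $s=r^{C_1}$, it sends $B(\rho_0,s/r^2)$ into $B(\rho_1,r^2)$. Let $\iota(\xi)=-\xi$. We choose cut-off functions with values in $[0,1]$:
\begin{itemize}
\item $f_0$ on $X$, supported in $B(\gamma(y),s)$;
\item $f_1$ on $X$, supported in $B(p_1,r)$;
\item $\Theta$ on $S^*X$, supported in $B(\rho_0,s/r^2)$.
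\end{itemize}
Each of them equals $1$ on the concentric ball of half the radius, and has $C^k$ norms bounded by powers of $r^{-1}$.

A unit vector $\xi$ above $B(\gamma(y),s)$ with $|\langle\xi,J\nu_0\rangle|\leq s$ lies within distance $Cs/r$ of $\rho_0$ or of $\iota(\rho_0)$. By \eqref{cross}, we have $|\langle\xi,J\nu_1\rangle|\geq\vartheta/4$ on $B(\rho_1,r^2)$. Since $\iota\circ\Phi^t=\Phi^{-t}\circ\iota$, we obtain on $S^*X$
\begin{align*}
f_0^2&\leq\Theta+\Theta\circ\iota+s^{-2}\langle\xi,f_0J\nu_0\rangle^2,\\
\Theta\circ\Phi^{-t}+\Theta\circ\iota\circ\Phi^t&\leq32\,\vartheta^{-2}\langle\xi,f_1J\nu_1\rangle^2 .
\end{align*}

We apply the functional $W$ of Appendix A to both inequalities. All the errors in \eqref{W1}--\eqref{W3} are negligible. By \eqref{align}, so are the two quantities $W\big(\langle\xi,f_iJ\nu_i\rangle^2\big)$. The second inequality then bounds $W(\Theta)+W(\Theta\circ\iota)$ from above by a negligible quantity, and the first one shows that $\int f_0^2u^2$ is negligible.

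On the other hand, $P\geq c$ on $B(p_0,r)$, and
\[
2\int f_0^2u^2=\int f_0^2P+\int f_0^2D\geq cs^2-Ch/s .
\]
Therefore $r^{2C_1}=O(h^{1/2}r^{-C_2})$, with $C_1$ and $C_2$ independent of $\alpha$. If $\alpha(2C_1+C_2)<\frac12$, this fails for small $h$. Hence $\N(u)>h^{-\alpha/2}$ for all small $h$.
\end{proof}

\appendix
\section{Reminder of semiclassical analysis}

Let $u$ solve \eqref{eigen} with $\|u\|_{L^2}=1$. On any closed manifold, we have (see \cite{Sog})
\begin{equation}\label{ball}
\int_{B(p,R)}u^2\leq CR\qquad\text{for all }p\in X\text{ and }h\leq R\leq c .
\end{equation}

Fix a cut-off $\chi_0\geq0$ supported in $(\frac12,2)$ and equal to $1$ near $1$. For real $f\in C^\infty(S^*X)$, set
\[
W(f)=\Re\big\langle\mathrm{Op}_h\big(\chi_0(|\xi|)f(x,\xi/|\xi|)\big)u,u\big\rangle .
\]
There exist $k$ and $C$, depending only on $(X,g)$ and on the quantization, such that the following estimates hold.
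\begin{align}
&W(f)\geq-Ch\|f\|_{C^k}\quad\text{if }f\geq0,\label{W1}\\
&|W(f\circ\Phi^t)-W(f)|\leq Che^{C|t|}\|f\|_{C^k}\quad\text{for all }t\in\R,\label{W2}\\
&W(f_0^2)=\int f_0^2u^2+O\big(h\|f_0\|_{C^k}^2\big),\qquad
W\big(\langle\xi,Z\rangle^2\big)=\int\langle V,Z\rangle^2+O\big(h\|Z\|_{C^k}^2\big).\label{W3}
\end{align}
Here $f_0$ is a function and $Z$ a vector field on $X$.

Estimate \eqref{W1} is the sharp G{\aa}rding inequality. Estimate \eqref{W3} follows from the composition formula, since a symbol vanishing on $S^*X$ contributes $O(h)$. For \eqref{W2}, the identity $\langle[h^2\Delta,\mathrm{Op}_h(\cdot)]u,u\rangle=0$ gives $\frac{d}{dt}W(f\circ\Phi^t)=O(h\|f\circ\Phi^t\|_{C^k})$, and $\|f\circ\Phi^t\|_{C^k}\leq Ce^{C|t|}\|f\|_{C^k}$. The calculus used here can be found in \cite[Chapters 4, 5 and 14]{Zw}.

\end{document}
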